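\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Sc}{\Sigma^{\rm cont}(\gamma)}
\newcommand{\hull}{\mbox{{\bf hull}}\, }
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\title[Arbitrary connections at infinity]{Asymptotics for arbitrary connections at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a family of connections on a compact Riemann surface which degenerates to an
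arbitrary Higgs bundle. We show that the Laplace transform of its transport matrices
continues with locally finite branching, and that the singularities are integrals of the
tautological form along continuous paths in the spectral curve. For families
transverse to the divisor at infinity, the order of growth at every singularity, on every
sheet, is at most $1/c-1$, where $c$ is the log canonical threshold of the spectral curve.
In genus at least two this order is attained for every spectral curve. Polynomial growth
holds for all such families exactly when the spectral curve has at worst nodes.
\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

Let $X$ be a compact Riemann surface of genus at least one. This paper concerns the
monodromy of a family of connections going to infinity in the moduli space $M_{DR}$, the
basic example being a pencil $(E,\nabla+t\theta)$. For a general Higgs bundle $(E,\theta)$,
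Simpson \cite{general} proved that the Laplace transform $f$ of a transport matrix of the
pencil has an analytic continuation with locally finite branching. He placed its
singularities among the integrals of the tautological form along piecewise liftings of the
path to the spectral curve. The main question he left open was whether $f$ has polynomial
growth at these points. He also asked whether continuous liftings suffice, and what happens
along other curves going to infinity. We answer these three questions, without any
assumption on $(E,\theta)$.

Let $(E_\hbar,\nabla_\hbar)$ be a family of vector bundles with $\hbar$-connection, depending
holomorphically on $\hbar^{1/N}$ near $0$ for some integer $N\geq1$. At $\hbar=0$ it is a
Higgs bundle $(E,\theta)$. Pencils, and more generally families transverse to the divisor at
infinity, have $N=1$. Put $t=1/\hbar$ and fix a path $\gamma$ from $p$ to $q$. Let $m(t)$ be
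the transport matrix of $t\nabla_\hbar$ along $\gamma$, in frames holomorphic in
$\hbar^{1/N}$. For $T$ large, its Laplace transform
$$
f(\zeta):=\int_T^\infty m(t)e^{-\zeta t}dt
$$
extends, by turning the contour, to the universal covering of a region $|\zeta|>R_0$. For a
pencil one can take $T=0$, which changes $f$ by an entire function.

By the {\em spectral curve} we mean the divisor $V\subset T^\ast X$ defined by the minimal
polynomial of $\theta$. It may be singular, reducible or non-reduced. Let $\alpha$ be the
tautological form, and $d$ the rank of the group of its periods on $V$. Let $\Sc$ be the set
of numbers $-\int_{\tilde\gamma}\alpha$, where $\tilde\gamma$ is a continuous path in $V$
whose projection is homotopic to $\gamma$ with fixed endpoints. (The sign is there because
$e^{-t\int\alpha}$ is horizontal for $d+t\alpha$.)

The {\em log canonical threshold} $c$ of $V$ is the supremum of the $c'$ such that
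$|\Phi|^{-2c'}$ is locally integrable for the local equations $\Phi$ of $V$. One has
$0<c\leq1$, and $c=1$ exactly when $V$ is reduced with at worst nodes; see \cite{Kollar}.
A singularity $\xi^n=x^k$ has threshold $\min(1,1/n+1/k)$, and a smooth component of
multiplicity $n$ has threshold $1/n$.

\begin{theorem}
\label{main}
For each $M>0$ there is a finite set $S_M\subset\Sc$, with $O((1+M)^d)$ elements, having the
following properties.
\begin{enumerate}
\item The function $f$ continues analytically along every piecewise linear path of length
$\leq M$ which starts in $|\zeta|>R_0$ and avoids $S_M$.
\item Suppose such a path is allowed to end at a point $\sigma\in S_M$. As $\zeta\to\sigma$ in
any sector of finite opening, the resulting branch satisfies
\begin{equation}
\label{growth}
\log|f(\zeta)|\leq C\,\delta^{1-N/c}\,(\log 1/\delta)^{N/c},\qquad \delta=|\zeta-\sigma| .
\end{equation}
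\end{enumerate}
In particular, if $N=1$ and $V$ has at worst nodes, every branch of $f$ has polynomial growth
at every singularity.
\end{theorem}

Define the {\em order} of a singularity as the infimum of the $k>0$ such that
$\log|f|\leq C\delta^{-k}$ on all sectors of finite opening. For $N=1$ the theorem bounds it
by $1/c-1$. There is no spectral curve for which this can be improved.

\begin{theorem}
\label{sharp}
Suppose $X$ has genus at least two, and let $V$ be any spectral curve with $c<1$. There are a
family with $N=1$ and spectral curve $V$, and a path $\gamma$, such that $f$ has a singularity
of order exactly $1/c-1$.
\end{theorem}

A single cusp, for instance, allows essential singularities of order $1/5$ and no worse.
Recall from \cite{general} that the exponential growth of $m$ is recorded by a compact convex
set $\hull(m)$, the conjugate indicator diagram.

\begin{corollary}
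\label{hullcor}
For any pencil, $\hull(m)$ is a polygon with vertices in $\Sc$, and for large $|t|$
$$
\log|m(t)|\leq\max_{\sigma\in\hull(m)}\Re(\sigma t)+C|t|^{1-c}\log|t| .
$$
\end{corollary}

These statements belong to the theory of resurgence of Ecalle and Voros \cite{Ecalle}
\cite{Voros}. Apart from \cite{general}, the closest earlier work is the book \cite{abmade},
which gives asymptotic expansions when $\theta$ is holomorphically diagonal. The question of
essential singularities comes up again in \cite[\S1]{KNPS}, in connection with WKB exponents.
In rank two, Getmanenko and Tamarkin \cite{GT} obtained analytic continuation results for
polynomial potentials by sheaf theory, and Nikolaev \cite{Nikolaev} treats resurgence of WKB
solutions on a Riemann surface when the turning points are simple. Schulz \cite{Schulz} finds
fractional powers of $t$ in the exponents for nilpotent Higgs fields. Essential singularities
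caused by characteristics of constant multiplicity are also familiar from the local ramified
Cauchy problem \cite{HLW}. We know of no earlier result relating the growth of $f$ to the
threshold of $V$.

From \cite{abmade} and \cite{general} we take the expansion in iterated integrals, the idea of
moving each cycle of integration separately, and the use of a length function to get local
finiteness. We do not rely on their estimates, and the cycles are moved in a different way.
We triangularize $\theta$ instead of diagonalizing it, so that no poles appear. All the cycles
are then obtained from one compact family of paths, parametrized by relaxed controls in the
sense of Young \cite{Young}. Moving them becomes a homotopy lifting problem for an endpoint
map, of the kind studied in \cite{BL}. This occupies \S\S\ref{triangular}--\ref{moving}.

For the growth, we show in \S\ref{gauge} that the contribution of one singularity is invariant
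under smooth gauge transformations, up to an exponentially smaller error. In
\S\S\ref{local}--\ref{choice} we construct a gauge in which that contribution is easy to
estimate. Theorem \ref{main} is proved in \S\ref{proofs} and Theorem \ref{sharp} in
\S\ref{optimality}.

\section{The differential system and the threshold}
\label{system}

Put $\nu=1/N$. Let $x$ be a global coordinate on the universal covering $\widetilde X$. By
Grauert's theorem the family of bundles is trivial over the product of $\widetilde X$ with a
disc. Horizontal sections are then the solutions of
\begin{equation}
\label{ode}
dy=(tA(x)+B(x,t))\,y\,dx,\qquad B=O(|t|^{1-\nu})\ \mbox{locally uniformly in }x.
\end{equation}
Here $A\,dx=-\theta$, and $B$ is holomorphic, with $t$ in the universal covering of
$|t|\geq T$. Let $\Phi(x,\xi)$ be the minimal polynomial of $A$. It is monic, say of degree
$n$, with holomorphic coefficients. Changing the sign in the fibers of $T^\ast X$, we regard
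$V$ as given by $\Phi=0$, and $\Sc$ as a set of integrals of $+\xi\,dx$.

Let $r$ be the rank. We may assume that {\em $y$ takes values in
$\cc^r\otimes\cc[\xi]_{<n}$ and $A$ is multiplication by $\xi$ modulo $\Phi$}. Indeed, call
this operator $A'$, let $\iota$ be the inclusion of the constant polynomials, and put
$e(\sum v_j\xi^j)=\sum A^jv_j$. Then $eA'=Ae$ and $e\iota=1$. With
$B'=\iota(Be-\partial_xe)$, the map $e$ sends solutions of the system $(A',B')$ to solutions
of \eqref{ode}. Hence $m=e(q)m'\iota$. Bases of $\cc[\xi]_{<n}$ will be tacitly tensored with
$\cc^r$.

We need a form of the classical computation of thresholds in dimension two
\cite{Varchenko} \cite{PSS}. Center the coordinates $(x,\xi)$ at a point of $V$. Let $\Phi_0$
be the Weierstrass polynomial of $\Phi$ there, $\lambda_l$ its roots with multiplicity, and
$e_{jl}\in(0,\infty]$ the order in $x$ of the Puiseux series $\lambda_j-\lambda_l$.

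\begin{lemma}
\label{threshold}
With the convention $0\cdot\infty=\infty$, the threshold at this point is
$$
c_0=\min_j\ \min_{a\geq0,\ b>0}\ \frac{a+b}{\sum_l\min(b,ae_{jl})} .
$$
For $x$ small and $\xi$ bounded, $|\Phi_0|\gtrsim(|x|\min_l|\xi-\lambda_l|)^{1/c_0}$.
\end{lemma}
\begin{proof}
Take the formula as the definition of $c_0$. If the root nearest to $\xi$ is $\lambda_j$, at
distance $\rho$, then $|\Phi_0|\asymp\prod_l\max(\rho,|x|^{e_{jl}})$. Writing $|x|=e^{-a}$ and
$\rho=e^{-b}$ gives the inequality. It implies that $|\Phi_0|^{-2c'}$ is integrable for
$c'<c_0$. Conversely, the set where $|x|\asymp\tau^a$ and $|\xi-\lambda_j|\leq\tau^b$ has
volume $\asymp\tau^{2a+2b}$, and on it $|\Phi_0|\lesssim\tau^{\sum_l\min(b,ae_{jl})}$. Letting
$\tau\to0$ shows that integrability forces $c'\leq c_0$.
\end{proof}

\section{Triangular form on a ramified covering}
\label{triangular}

Fix a finite subset of $X$ containing the points where distinct eigenforms of $\theta$ come
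together. Let $Y\to X$ be a finite connected covering, ramified only over this subset, on
which the eigenforms are single-valued. Let $Z$ be the universal covering of $Y$, realized as
a disc or the plane with coordinate $z$. The preimage $\Rr\subset Z$ of our finite subset is
the set of {\em turning points}. We regard $\gamma$ as a smooth path from $p$ to $q$ in $Z$;
the endpoints may be turning points.

The roots $\lambda_1,\ldots,\lambda_n$ of $\Phi$ are holomorphic on $Z$. Let $\Jj$ index the
distinct ones. For $i\in\Jj$ let $g_i$ be a primitive of $\lambda_i\,dx$, and put
$g_{ij}=g_i-g_j$. The forms $dg_i$ come from $Y$, and for $i\neq j$ the zeros of $dg_{ij}$ lie
in $\Rr$. Matrices are divided into blocks indexed by $\Jj$, and $G$ denotes the diagonal
matrix equal to $g_i$ on the $i$-th block.

Consider the basis $e_j=t^{(j-1)\nu/n}\prod_{l<j}(\xi-\lambda_l)$, $1\leq j\leq n$. Since
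$Ae_j=\lambda_je_j+t^{-\nu/n}e_{j+1}$, with $e_{n+1}=0$, the system becomes
$$
dy=(t\,dG+b)y,\qquad b=O(|t|^{1-\nu/n}).
$$
The matrix of one-forms $b$ is holomorphic on all of $Z$. Solving by iteration gives
\begin{equation}
\label{expansion}
m(t)=m_q(t)\Big(\sum_I\int_{\Delta_k}e^{tg_I}b_I\Big)m_p(t),
\end{equation}
where $m_p$ and $m_q$ are changes of frame, of polynomial growth in $t$. The sum is over
$I=(i_0,\ldots,i_k)\in\Jj^{k+1}$ with $k\geq0$. With $z_0=p$ and $z_{k+1}=q$,
$$
g_I=\sum_{a=0}^k\big(g_{i_a}(z_{a+1})-g_{i_a}(z_a)\big),\qquad
b_I=b_{i_ki_{k-1}}(z_k)\wedge\cdots\wedge b_{i_1i_0}(z_1).
$$
For $k=0$, $b_I$ is the projector on the block $i_0$. The simplex
$\Delta_k=\{0\leq s_1\leq\cdots\leq s_k\leq1\}$ is oriented by $ds_k\wedge\cdots\wedge ds_1$,
and for the moment it is mapped to $Z^k$ by $z_a=\gamma(s_a)$.

Put $\hat b_I(\zeta)=\int_T^\infty m_qb_Im_p\,e^{-\zeta t}dt$. This is a holomorphic $k$-form
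on $Z^k$. Turning the contour, first along $|t|=T$ and then along a ray, continues it in
$\zeta$ to the universal covering of $\cc^\ast$.

\section{Cycles defined by a control}
\label{controls}

A {\em history} is a tuple $\mu=(\mu_i)_{i\in\Jj}$ of nonnegative functions in
$L^\infty[0,1]$ with sum $1$. Histories form a convex set $\Hh$, compact for the weak$^\ast$
topology. A function on $\Hh$ is called {\em smooth} if it is a $C^\infty$ function of
finitely many moments $\int\mu_i\eta\,ds$, with $\eta\in C^\infty[0,1]$. Such functions
separate points, so they provide partitions of unity.

\begin{definition}
A {\em control} is a map $w=(w_i):\Hh\times[0,1]\to\cc^\Jj$ of the form
$\sum_l\varphi_l(\mu)w^l(s)$, the sum being finite and all factors smooth. It is
{\em admissible} if each of the paths
$$
z_\mu(s)=p+\int_0^s\sum_i\mu_iw_i
$$
stays in $Z$ and ends at $q$. In that case we put
$g(\mu)=\int_0^1\sum_i\mu_iw_i\,g_i'(z_\mu)\,ds$.
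\end{definition}

If $h(\mu,s)$ is continuous on $\Hh\times[0,1]$, then so is $\int_0^s\mu_ih$. Thus $z_\mu(s)$
and $g(\mu)$ are continuous. The {\em initial control} is $w_i=d\gamma/ds$, for which all the
paths equal $\gamma$. We take $R_0$ larger than the corresponding $\sup|g|$.

A multi-index $I$ and a point of $\Delta_k$ determine a history, with $\mu_{i_a}=1$ between
$s_a$ and $s_{a+1}$ (where $s_0=0$, $s_{k+1}=1$). An admissible control therefore gives smooth
maps
$$
\Delta_k\to Z^k,\qquad z_a=z_\mu(s_a),
$$
under which $g_I$ pulls back to $g(\mu)$. They send the faces of $\Delta_k$ into the
hypersurfaces $z_a=z_{a+1}$, $0\leq a\leq k$. From now on, integrals over $\Delta_k$ are taken
using these maps.

\begin{lemma}
\label{mass}
Fix an admissible control and a smooth function $\chi$ on $\Hh$. There is a constant $C$,
independent of $I$, such that $|\omega_1\wedge\cdots\wedge\omega_k|\leq C^k$ on $\Delta_k$
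whenever each $\omega_j$ is the pullback by some $z_a$ of a covector of norm $\leq1$. The same
holds if one of the $\omega_j$ is replaced by $d\chi$.
\end{lemma}
\begin{proof}
Write $i(s)=i_a$ for $s_a<s<s_{a+1}$, so that
$$
z_a=p+\sum_l\varphi_l(\mu)\int_0^{s_a}w^l_{i(s)}(s)\,ds .
$$
The derivatives of $\varphi_l$ and $\chi$ with respect to any $s_b$ are bounded independently
of $I$. The derivative of the integral with respect to $s_b$ is bounded, vanishes for $a<b$,
and does not depend on $a$ for $a>b$. So the sequence $a\mapsto\partial z_a/\partial s_b$,
which starts at $0$, has uniformly bounded total variation.

Expanding the covectors, it suffices to bound a determinant whose rows are the gradients of
some of the $\Re z_a$, some of the $\Im z_a$, and possibly $\chi$. Take successive differences
of the rows within each of the first two groups. Every column then has bounded $\ell^1$ norm,
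and Hadamard's inequality applies.
\end{proof}

\begin{proposition}
\label{formula}
Let $w_\tau$, $0\leq\tau\leq1$, be a piecewise affine path of admissible controls starting at
the initial one, and write $g^\tau$ for the corresponding functions on $\Hh$. Let $\zeta_\tau$
be a path with $|\zeta_0|>R_0$ and $\zeta_\tau\notin g^\tau(\Hh)$. Then $f$ continues along
$\zeta_\tau$, and near $\zeta_1$ it is given, using the control $w_1$, by
\begin{equation}
\label{series}
f(\zeta)=\sum_I\int_{\Delta_k}\hat b_I(\zeta-g_I).
\end{equation}
The argument of $\zeta-g^\tau(\mu)$ is to be followed by continuity in $(\tau,\mu)$.
\end{proposition}
\begin{proof}
For each $\tau$, Lemma \ref{mass} bounds the series near $\zeta_\tau$ by a multiple of
$$
\int_T^\infty t^C\sum_k\frac{(Ct^{1-\nu/n})^k}{k!}\,e^{-\delta t}dt<\infty
$$
for some $\delta>0$. For $\tau=0$ its sum is $f$, by \eqref{expansion}. Each integrand is a
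holomorphic form of top degree on $Z^k$, so it is closed and restricts to zero on
hypersurfaces. By Stokes' theorem the series for nearby values of $\tau$ agree term by term.
\end{proof}

\section{Moving the cycles}
\label{moving}

Choose disjoint closed discs $\dd_P$ around the turning points, lifted from $Y$. Choose a
smooth density $\varpi|dz|\geq0$, also lifted from $Y$, which vanishes exactly on these discs.
It defines a pseudo-distance $d_\varpi$ on $Z$, with compact balls. For an admissible control
put
$$
L(\mu)=\int_0^1\sum_i\mu_i|w_i|\,ds,\qquad
\ell(\mu)=\int_0^1\varpi(z_\mu)\sum_i\mu_i|w_i|\,ds .
$$
Fix a bound $\ell_\ast$. Let $Z_0\subset Z$ be a closed disc whose interior contains the
$d_\varpi$-ball of radius $\ell_\ast$ about $p$, and whose boundary misses $\Rr$. Let
$\Sigma_\ast$ be the set of all values $g_I(P_1,\ldots,P_k)$ with $P_a\in\Rr$ and
$$
\sum_{a=0}^kd_\varpi(P_a,P_{a+1})\leq\ell_\ast,\qquad P_0=p,\quad P_{k+1}=q .
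$$

Only $O(1+\ell_\ast)$ steps in such a sequence have $P_a\neq P_{a+1}$. They can be subdivided
into $O(1+\ell_\ast)$ steps of bounded length between points of $\Rr$ and translates of $p$
and $q$. Since $Y$ is compact, the integrals of the $dg_i$ over these short steps take
finitely many values. Hence $\Sigma_\ast$ lies in a ball of radius $O(1+\ell_\ast)$ in a fixed
finitely generated subgroup of $\cc$. In particular it is finite. The set $\Sc$ lies in
finitely many cosets of the period group of $V$, so
\begin{equation}
\label{count}
\#(\Sigma_\ast\cap\Sc)=O((1+\ell_\ast)^d).
\end{equation}

A {\em switch} of $\mu$ is a triple $(s_0,i,j)$, with $i\neq j$, such that $s_0$ lies in the
essential supports of both $\mu_i$ and $\mu_j$.

\begin{lemma}
\label{switch}
There is $c_1>0$, independent of the control, with the following property. If
$\ell(\mu)\leq\ell_\ast$ and $\dist(g(\mu),\Sigma_\ast)\geq\delta$, where $0<\delta\leq1$,
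then $\mu$ has a switch at which
$$
|g_{ij}'(z_\mu(s_0))|\geq c_1\delta/(1+L(\mu)).
$$
\end{lemma}
\begin{proof}
Suppose $|g_{ij}'|\leq\epsilon$ at all switches, with $\epsilon$ small. It suffices to show
that $g(\mu)$ is within $C\epsilon(1+L(\mu))$ of $\Sigma_\ast$.

We first modify the $g_i$ near each turning point $P\in Z_0$. Let $k_0\geq2$ exceed the
orders of vanishing of all the $g_{ij}-g_{ij}(P)$, $i\neq j$. Expand $g_i$ at $P$, counting
the whole remainder as the term of degree $k_0$. For $2\leq k\leq k_0$, multiply the term of
degree $k$ by a standard cutoff function, the same for all $i$, equal to $0$ for
$|z-P|\leq C\epsilon^{1/(k-1)}$ and to $1$ beyond twice this radius. The resulting functions
$\tilde g_i$ are within $O(\epsilon)$ of the $g_i$ in $C^1(Z_0)$. The radii increase with $k$.
So for $C$ large, the set $\{|g'_{ij}|<2\epsilon\}$ is covered by small discs about turning
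points $P$ on which $\tilde g_i-\tilde g_j$ is the constant $g_{ij}(P)$.

By compactness there is $\eta>0$ such that, if the supports of $\mu_i$ and $\mu_j$ both meet
an interval of length $\leq2\eta$, then $|g_{ij}'(z_\mu)|<2\epsilon$ on that interval. Divide
$[0,1]$ into intervals $[s_a,s_{a+1}]$ of length $\leq\eta$, and choose $i_a$ such that the
support of $\mu_{i_a}$ meets the $a$-th one. On that interval $d\tilde g_i=d\tilde g_{i_a}$
along the path, for every index $i$ which occurs. With $z_a=z_\mu(s_a)$ we get
$$
\int_0^1\sum_i\mu_i\,d\tilde g_i(w_i)\,ds
=\sum_a\big(\tilde g_{i_a}(z_{a+1})-\tilde g_{i_a}(z_a)\big).
$$
The left side is $g(\mu)+O(\epsilon L(\mu))$. On the right, whenever $i_{a-1}\neq i_a$ the
point $z_a$ lies in one of the small discs, and can be replaced by its center. So the right
side is an element of $\Sigma_\ast$, up to an error $O(\epsilon)$ from the two endpoints.
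\end{proof}

Let $C_0=1+\sup 2\varpi/|g_{ij}'|$, the supremum being over $Z-\Rr$ and $i\neq j$. It is
finite, because the ratio comes from $Y$ and vanishes near the turning points. It does not
depend on $\ell_\ast$.

\begin{proposition}
\label{lifting}
Let $F_\tau$, $0\leq\tau\leq1$, be a smooth time-dependent vector field supported in a compact
subset of $\cc-\Sigma_\ast$, with flow $\phi_\tau$. Suppose
$$
\int_\gamma\varpi|dz|+C_0\int_0^1\sup|F_\tau|\,d\tau<\ell_\ast .
$$
For every $\epsilon>0$ there is a piecewise affine path of admissible controls, starting at
the initial one, with $\ell\leq\ell_\ast$ and $|g^\tau-\phi_\tau\circ g^0|\leq\epsilon$ on
$\Hh$.
\end{proposition}
\begin{proof}
Let $w$ be admissible with $\ell\leq\ell_\ast$. Consider a variation $v$ such that
$\dot z(s):=\int_0^s\sum\mu_iv_i$ vanishes at $s=1$. Define the following continuous functions
of $\mu$:
\begin{align*}
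\|v\|&=\int_0^1\sum_i\mu_i|v_i|\,ds,\\
g'(v)&=\int_0^1\sum_i\mu_i\big(g_i'(z_\mu)v_i+g_i''(z_\mu)\dot z\,w_i\big)ds,\\
\ell'(v)&=\int_0^1\sum_i\mu_i\big(\varpi(z_\mu)|v_i|+|d\varpi(z_\mu)|\,|\dot z|\,|w_i|\big)ds .
\end{align*}
The second is linear in $v$ and the others are seminorms. Replace $w$ by $w+hv$, with
$h\|v\|$ small. By Taylor's formula $g$ changes by $hg'(v)$ and $\ell$ increases by at most
$h\ell'(v)$, up to errors $O((1+L)h^2\|v\|^2)$.

We claim that for any $\tau$ and $h>0$ there is a control $v$ such that, for all $\mu$, we have
$\dot z(1)=0$ and
\begin{equation}
\label{step}
|g'(v)-F_\tau(g)|<h,\quad \|v\|<C(1+L),\quad \ell'(v)<C_0\sup|F_\tau|+h .
\end{equation}
Here $C$ depends only on $\ell_\ast$ and $F$. The conditions are convex in $v$ and the
inequalities are open in $\mu$. By a partition of unity, it suffices to achieve them at one
history $\mu^0$, with $\dot z(1)=0$ nearby.

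If $F_\tau(g(\mu^0))=0$, take $v=0$. Otherwise let $(s_0,i,j)$ be the switch given by Lemma
\ref{switch}. Let $\eta\geq0$ be a bump function which is positive at $s_0$. For $\mu$ near
$\mu^0$ put
$$
v_i=\eta\Big/\int\mu_i\eta,\qquad v_j=-\eta\Big/\int\mu_j\eta,
$$
the other components being zero. Then $\|v\|=2$ and $|\dot z|\leq1$, and $\dot z$ vanishes at
$s=1$ and outside the support of $\eta$. As this support shrinks to $s_0$, the values of
$g'(v)$ and $\ell'(v)$ at $\mu^0$ tend to those of $g_{ij}'$ and $2\varpi$ at
$z_{\mu^0}(s_0)$. Multiplying $v$ by $F_\tau(g(\mu^0))/g_{ij}'(z_{\mu^0}(s_0))$ proves the
claim.

Now divide $[0,1]$ into steps of length $h$, and at each step pass linearly from $w$ to
$w+hv$. The quantity $1+\sup L$ is multiplied by at most $1+Ch$ at each step, so it stays
bounded independently of $h$. The errors above are therefore $O(h^2)$ per step. For small $h$
it follows from \eqref{step} that $\ell$ remains below $\ell_\ast$, and that $g^\tau(\mu)$
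follows Euler's scheme for $F_\tau$ with total error $O(h)$.
\end{proof}

Given $M$, we now fix $\ell_\ast=\int_\gamma\varpi|dz|+C_0(M+3)$.

\begin{corollary}
\label{continuation}
The function $f$ continues along every piecewise linear path of length $\leq M+1$ which starts
in $|\zeta|>R_0$ and avoids $\Sigma_\ast$.
\end{corollary}
\begin{proof}
Parametrize the path smoothly as $\zeta_\tau$. Let $F_\tau$ be its velocity, cut off outside a
small disc about $\zeta_\tau$. Then $\phi_\tau(\zeta_0)=\zeta_\tau$, so $\zeta_\tau$ stays at a
positive distance from $\phi_\tau(g^0(\Hh))$. Apply Propositions \ref{lifting} and
\ref{formula}.
\end{proof}

\section{Localized transport and gauge transformations}
\label{gauge}

Fix $t$ and an admissible control whose paths lie in $Z_0$. A {\em frame} is a smooth
invertible matrix function $W$ on $Z_0$, not necessarily holomorphic. Its connection form is
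$$
\beta=W^{-1}\big((tA+B)W\,dx-dW\big),
$$
and $d\beta=\beta\wedge\beta$. For a smooth function $\chi$ on $\Hh$, define the
{\em localized transport}
$$
m_\chi(W)=W(q)\Big(\sum_I\int_{\Delta_k}\chi\cdot
\beta_{i_ki_{k-1}}(z_k)\wedge\cdots\wedge\beta_{i_1i_0}(z_1)\Big)W(p)^{-1}.
$$
The series converges by Lemma \ref{mass}. The frame $W_0=(e_1,\ldots,e_n)e^{tG}$ has
$\beta_{ji}=b_{ji}e^{tg_{ij}}$. So $m_\chi(W_0)$ is, up to bounded factors at the ends, the
expansion \eqref{expansion} with $\chi$ inserted under the integral signs.

The next lemma is a localized version of a familiar computation with iterated integrals
\cite{Chen}.

\begin{lemma}
\label{invariance}
Let $W$, $W'$ be frames with connection forms $\beta$, $\beta'$, and put $H=(W')^{-1}W$. Then
$$
m_\chi(W)-m_\chi(W')=W'(q)\Big(\sum_{I,\ k\geq1}\int_{\Delta_k}d\chi\wedge\Theta_I\Big)W(p)^{-1},
$$
where, the factor at $z_a$ always being taken in the block $(i_a,i_{a-1})$,
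$$
\Theta_I=\sum_{a=1}^k(-1)^{k-a}\beta'(z_k)\cdots\beta'(z_{a+1})\,H(z_a)\,
\beta(z_{a-1})\cdots\beta(z_1).
$$
\end{lemma}
\begin{proof}
Apply Stokes' theorem to $\chi\Theta_I$ and sum over $I$ of a given length. In the boundary of
$\Delta_k$, the face $s_k=1$ has sign $+$, the face $s_a=s_{a+1}$ has sign $(-1)^{k-a}$, and
the face $s_1=0$ has sign $(-1)^k$.

On $s_a=s_{a+1}$ the history does not involve $i_a$, and $z_a=z_{a+1}$. Summing over $i_a$
multiplies the two adjacent matrices. In view of
$$
d\beta'=\beta'\wedge\beta',\qquad dH=\beta'H-H\beta,\qquad d\beta=\beta\wedge\beta,
$$
these faces contribute exactly the sum of the integrals $\int_{\Delta_{k-1}}\chi\,d\Theta_{I'}$.
On $s_k=1$ only the term $a=k$ survives, and gives
$H(q)\int_{\Delta_{k-1}}\chi\,\beta\cdots\beta$. On $s_1=0$ only $a=1$ survives, and gives
$-\int_{\Delta_{k-1}}\chi\,\beta'\cdots\beta'H(p)$. When we sum over $k$, the integrals of
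$\chi\,d\Theta$ cancel. All the series converge absolutely by Lemma \ref{mass}.
\end{proof}

\section{Solutions near the turning points}
\label{local}

In this section and the next, $t$ is real and tends to $+\infty$. Put
$$
\kappa=t^{1-c\nu},\qquad K=\kappa\log t .
$$
A matrix is said to be $e^{O(K)}$ if its norm is at most $e^{CK}$. We begin with the usual
block diagonalization, going back to Hukuhara and Sibuya; see \cite{Wasow}.

\begin{lemma}
\label{split}
Let $y'=(\Lambda+B)y$ be a holomorphic system on a closed parallelogram, with $\Lambda$
diagonal. Divide the indices into classes, and write $B=B_d+B_o$ for the corresponding
diagonal and off-diagonal parts. Suppose that for each ordered pair $(j,l)$ in different
classes, every point can be reached from one base point by a path along which
$\Re((\Lambda_j-\Lambda_l)dz)\leq-\gamma_0|dz|$. Suppose $\sup\|B\|/\gamma_0$ is less than a
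constant depending only on the rank. Then there is a holomorphic off-diagonal $\Xi$, with
$\|\Xi\|\leq C\sup\|B_o\|/\gamma_0\leq 1/2$, such that the gauge transformation $1+\Xi$ changes
$B$ into $B_d+(B_o\Xi)_d$.
\end{lemma}
\begin{proof}
The condition on $\Xi$ is
$\Xi'=[\Lambda,\Xi]+(B+B\Xi)_o-\Xi(B+B\Xi)_d$. Integrating each entry from its base point
gives a right inverse of $\partial_z-\operatorname{ad}\Lambda$ of norm $\leq C/\gamma_0$. The
contraction principle applies.
\end{proof}

The threshold enters through the choice of basis in the next lemma. This basis is of the same
type as the Takenaka--Malmquist bases of rational functions.

\begin{lemma}
\label{basis}
Let $\Phi_0=\prod(\xi-\lambda_l)$ be as in Lemma \ref{threshold}, and let $A$ be multiplication
by $\xi$ modulo $\Phi_0$. Let $x$ vary in a sufficiently narrow small sector, with
$|x|\gtrsim h^c$, where $h>0$ is small. For a suitable fixed $\vartheta$, put
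$\varrho=e^{\ii\vartheta}h^c/x$. Then the polynomials
$$
Q_j=\prod_{l<j}(\xi-\lambda_l-\varrho)\prod_{l>j}(\xi-\lambda_l)
$$
form a basis, whose matrix $Q$ satisfies
\begin{gather*}
Q=O(1),\qquad Q^{-1}=O(|\varrho|/h),\qquad Q^{-1}AQ=\diag(\lambda_l)+O(\varrho),\\
Q^{-1}\partial_xQ=O(|\varrho|/h+1/|x|).
\end{gather*}
On compact subsets of $Z-\Rr$ the same holds for $\Phi$, with $\varrho=h^c$ and without the
term $1/|x|$.
\end{lemma}
\begin{proof}
One has $(\xi-\lambda_j)Q_j=\Phi_0-\varrho\sum_{l<j}Q_l$, which gives the formula for $A$.
The arguments of $1/x$ and of the nonzero $\lambda_j-\lambda_l$ vary little in the sector. So
we can choose $\vartheta$ such that $|\lambda_j-\lambda_l-\varrho|\geq2\epsilon|\varrho|$ for
all $j,l$ and a fixed $\epsilon>0$. Let $\mathcal C$ be the boundary of the union of the discs
of radius $\epsilon|\varrho|$ about the roots. The coefficient of $Q_j$ in a polynomial $R$ is
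$$
-\frac{\varrho}{2\pi\ii}\int_{\mathcal C}\frac{R(\xi)}{\Phi_0(\xi)}\,
\frac{\prod_{l<j}(\xi-\lambda_l)}{\prod_{l\leq j}(\xi-\lambda_l-\varrho)}\,d\xi .
$$
Indeed for $R=Q_k$ the integrand has no pole inside $\mathcal C$ if $k<j$, and none outside if
$k>j$; for $k=j$ one computes a single residue. On $\mathcal C$ we have
$|\xi-\lambda_l|\asymp|\xi-\lambda_l-\varrho|\gtrsim|\varrho|$, so the coefficient is
$O(|\varrho|\sup_{\mathcal C}|R/\Phi_0|)$. By Lemma \ref{threshold}, $|\Phi_0|\gtrsim h$ on
$\mathcal C$. This bounds $Q^{-1}$.

Let $n_0$ be the degree of $\Phi_0$ and put $\rho=|\varrho|+\max|\lambda_l|$. On $\mathcal C$
we have $x\,\partial_xQ_j=O(\rho^{n_0-1})$. Suppose that $|\varrho|\geq\max|\lambda_l|$, or
that $\Phi_0=0$ is smooth. Then $|\Phi_0|\gtrsim|\varrho|\rho^{n_0-1}$ on $\mathcal C$; in the
smooth case this is because the roots are at mutual distances $\asymp\max|\lambda_l|$. So
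$Q^{-1}\partial_xQ=O(1/|x|)$. In the remaining case $n_0\geq2$ and
$\Phi_0=\xi^{n_0}+O(|x\xi|+|x|^2)$, which forces $|\lambda_l|^{n_0-1}=O(|x|)$. Then
$\partial_xQ_j$ is bounded on $\mathcal C$, and we get $O(|\varrho|/h)$.

Away from $\Rr$, distinct roots stay apart and $\partial_xQ_j$ is bounded. Multiplicities are
at most $1/c$, so again $|\Phi|\gtrsim h$ on $\mathcal C$, and the same proof applies.
\end{proof}

We use this with $h=t^{-\nu}$. In the basis $Q$, the matrix of the system \eqref{ode} is then
$t\diag(\lambda_l)+O(\kappa)$ away from $\Rr$, and $t\diag(\lambda_l)+O(\kappa/|x|)$ in the
sectors. Both $Q$ and $Q^{-1}$ are bounded by a power of $t$.

\begin{definition}
A fundamental solution $W$ of \eqref{ode}, depending on $t$, is {\em adapted} on a set $U$ if
$We^{-tG}$ and its inverse are $e^{O(K)}$ uniformly on $U$.
\end{definition}

If $W$ and $W\Gamma$ are both adapted on $U$, then the constant matrix $\Gamma$ satisfies
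\begin{equation}
\label{transition}
|\Gamma_{ji}|\leq e^{O(K)}\inf_Ue^{t\Re g_{ij}} .
\end{equation}
Around any point of $Z-\Rr$, Lemma \ref{split} applies on a small square with generic sides.
It gives an adapted solution
\begin{equation}
\label{regular}
W=Q(1+\Xi)e^{tG}D^{-1},
\end{equation}
where $\Xi=o(1)$ is block off-diagonal, $D$ is block diagonal, $D^{-1}dD=O(\kappa)$, and
$D^{\pm1}=e^{O(K)}$.

At a turning point $P$, center $x$ and choose a coordinate $u$ with $x=u^e$. Say that $i$ and
$j$ are in the same {\em cluster} if $\lambda_i(P)=\lambda_j(P)$.

\begin{proposition}
\label{sectors}
A disc $|u|\leq\rho_0$ is covered by the origin and the interiors of finitely many closed
sectors $U$ with vertex $P$, carrying adapted solutions $W_U$. The matrices $W_U^{-1}W_{U'}$
are block diagonal with respect to the clusters. The sectors and $\rho_0$ depend only on $A$.
\end{proposition}
\begin{proof}
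Normalize the primitives by $G(P)=0$. Near $x=0$, the Chinese remainder theorem decomposes $A$
into pieces corresponding to the clusters. In a suitable constant basis, each piece is as
close as we like to a constant scalar on a small square about $x=0$. Apply Lemma \ref{split}
there, with $\Lambda$ equal to $t$ times these scalars. The off-diagonal part is
$O(t^{1-\nu})$, so $\Xi=O(t^{-\nu})$. The system becomes a direct sum of systems of the form
\eqref{ode}, one for each cluster. It suffices to treat one of them. After twisting by a
scalar exponential, its roots vanish at $P$.

For $i\neq j$ write $g_{ij}=c_{ij}u^{d_{ij}}(1+O(u))$, and let $d_1<\cdots<d_k$ be the values
taken by the $d_{ij}$. They are greater than $e$. Given a direction $\varphi$, consider the
strip
$$
\log u=\tau+\ii\varphi+\upsilon e^{\ii\psi},\qquad\tau\leq\tau_\infty,\quad|\upsilon|\leq\eta .
$$
Choose $\psi$ generic, then $\eta$ small and generic, and then $\tau_\infty$ very negative.
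We get $|\Re\,dg_{ij}|\gtrsim|dg_{ij}|$ along the two horizontal sides, and along all the
slanted segments. Any point of a parallelogram $\tau'\leq\tau\leq\tau_\infty$ can then be
reached from a suitable vertex, along a horizontal side and a slanted segment, with
$\Re g_{ij}$ decreasing at a rate comparable to $|dg_{ij}|$.

Define $\tau_0$ by $e^{e\tau_0}=t^{-c\nu}$, and $\tau_l$ by $te^{d_l\tau_l}=C_\ast\kappa$ for
$1\leq l\leq k$, with $C_\ast$ a large constant. For large $t$ we have
$\tau_0<\tau_1<\cdots<\tau_k<\tau_{k+1}:=\tau_\infty$. On $\tau\geq\tau_0$ use the basis $Q$.
With respect to $\log u$, the system is $t\,dG+O(\kappa)$. Now apply Lemma \ref{split}
successively for $l=1,\ldots,k$. At the $l$-th step we work on $\tau\geq\tau_l$, inside each
block obtained so far, and separate the pairs with $d_{ij}=d_l$. For these pairs
$\gamma_0\gtrsim C_\ast\kappa$, so the lemma applies, and the form $t\,dG+O(\kappa)$ is
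preserved. After the last step all the indices in $\Jj$ are separated.

Let $W$ be the solution which equals $e^{tG}$ in the final gauge at one point with
$\tau=\tau_\infty$. Let $y$ be a column of $W$ in the block $i$. On
$\tau_l\leq\tau\leq\tau_{l+1}$, and in the $l$-th gauge, $y$ only has components $j$ with $j=i$
or $d_{ij}>d_l$. For these, $t\,dg_{ij}=O(\kappa)$ in that range. So $e^{-tg_i}y$ satisfies an
equation with coefficients $O(\kappa)$. The total length is $O(\log t)$, and Gronwall's lemma
gives $e^{-tg_i}y=e^{O(K)}$ for $\tau\geq\tau_0$. For $\tau\leq\tau_0$ we have
$t|x|=O(\kappa)$, and the same bound follows directly from \eqref{ode}.

Finally $d\log\det(We^{-tG})=\operatorname{tr}B\,dx=O(\kappa)$. So the determinant is bounded
below by $e^{-CK}$, and the inverse of $We^{-tG}$ is $e^{O(K)}$ too. Thus $W$ is adapted on a
sector around the direction $\varphi$. Finitely many such sectors cover all directions.
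\end{proof}

\section{Choice of a gauge}
\label{choice}

\begin{lemma}
\label{filling}
Let $H$ be a smooth contractible loop in $GL_k(\cc)$ with $|H^{-1}dH|\leq K$, where $K\geq1$.
It extends to a smooth map on the unit disc, independent of the radius near the boundary, with
$|H^{-1}dH|\leq C_kK$.
\end{lemma}
\begin{proof}
By the Iwasawa decomposition, the left invariant metric is uniformly equivalent to a product
metric on $(GL_k/U_k)\times U_k$. The first factor has nonpositive curvature, so we can cone
off the loop by geodesics. In the second factor, lift the loop to $\rr\times SU_k$, and cone
off its component in $\rr$.

For $SU_k$, cut a collar of width $1/K$ into about $K$ squares. Send the inside of the collar
to the identity, and the radial edges to shortest geodesics. After rescaling, the boundary of
each square is a loop with bounded Lipschitz constant. Since $SU_k$ is compact and simply
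connected, it can be filled with bounded Lipschitz constant. Finally add a collar on which the
map is radially constant, and smooth.
\end{proof}

\begin{proposition}
\label{goodgauge}
There are constants $\delta_1>0$ and $C_1$, depending only on $A$ and $Z_0$, with the following
property. For every small $\epsilon>0$ there are smooth real functions $\psi_i$ on $Z_0$, within
$C_1\epsilon$ of $\Re g_i$ in $C^1$ norm and equal to $\Re g_i$ at $p$ and $q$, and for large
$t$ a frame $W$ with connection form $\beta$, such that (1)--(3) hold. We write $\psi$ for the
block diagonal matrix of the $\psi_i$, and $\psi_{ij}=\psi_i-\psi_j$.
\begin{enumerate}
\item $\|e^{t\psi}W^{-1}\|\leq e^{O(K)+C_1\epsilon t}$ on $Z_0$, and
$(We^{-t\psi})^{\pm1}=e^{O(K)}$ at $p$ and $q$.
\item $\beta_{ii}=O(K)$.
\item For $i\neq j$ and each $z\in Z_0$, at least one of the following holds:
\begin{enumerate}
\item[(a)] $|\beta_{ji}(z)|\leq e^{t(\psi_{ij}(z)-\delta_1)}$;
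\item[(b)] $z$ lies in a disc $\dd_P$ with $\lambda_i(P)=\lambda_j(P)$, and
$$
\psi_{ij}(z)\geq\Re g_{ij}(P),\qquad|\beta_{ji}(z)|\leq O(K)\,e^{t\Re g_{ij}(P)} .
$$
\end{enumerate}
\end{enumerate}
The constants in the symbols $O$ may depend on $\epsilon$ and $B$.
\end{proposition}
\begin{proof}
{\em Walls.} When working near a turning point $P$ we normalize $G(P)=0$. Take $\rho_0$ so small
that the disc $|u|\leq\rho_0$ lies in $\dd_P\cap Z_0$, and contains $p$ or $q$ at most as its
center. Shrink the sectors of Proposition \ref{sectors} so that only consecutive ones overlap.
Call the overlaps {\em walls}. We may assume that every $\Re g_{ij}$, $i\neq j$, is nowhere
zero on each wall minus its vertex.

Apply \eqref{transition} at the vertex and at the outer end of a wall. It shows that the
transition matrix $\Gamma$ across the wall is $e^{O(K)}$, and that
$$
|\Gamma_{ji}|\leq e^{O(K)-3\delta t}\quad\mbox{if }\Re g_{ij}<0\mbox{ on the wall},
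$$
for a fixed $\delta>0$. The matrices with these two properties form an algebra $\mathcal T$.
Choose $\rho<\rho_0/2$ so that all $|g_{ij}|\leq\delta$ for $|u|\leq\rho$.

{\em Gluing away from the turning points.} Let $W$ be adapted on an open subset of $Z-\Rr$. Let
$D^{-1}$ be the block diagonal part of $Q^{-1}We^{-tG}$, and put $\widehat W=WD$. For the
solution \eqref{regular} this agrees with the earlier $D$. Any other adapted solution is locally
$W\Gamma$, with $W$ as in \eqref{regular}. For $i\neq j$ the function $\Re g_{ij}$ has no local
minimum. So by \eqref{transition}, $e^{tG}\Gamma e^{-tG}$ differs from the block diagonal part
of $\Gamma$ by an exponentially small matrix, and similarly for $\Gamma^{-1}$. It follows that,
locally uniformly, every adapted solution has $D^{\pm1}=e^{O(K)}$ and $D^{-1}dD=O(\kappa)$, and
that any two satisfy
\begin{equation}
\label{overlap}
\widehat W'=\widehat W(1+e^{-tG}Re^{tG}),\qquad R,\ dR\ \mbox{exponentially small}.
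\end{equation}

Remove the discs $|u|<\rho/2$ from $Z_0$, and cover what remains by finitely many open sets
carrying adapted solutions $W_U$. Put $W=\sum\chi_U\widehat W_U$ for a partition of unity
$\chi_U$. For $|u|\leq\rho$ use only the sectors, with $\chi_U$ depending only on $\arg u$. By
\eqref{overlap}, $W$ is a frame satisfying (1), (2) and (3a) with $\psi_i=\Re g_i$.

On the annulus $\rho/2\leq|u|\leq\rho$ write $W=W_UH$, so that $\beta=-H^{-1}dH$. The matrix $H$
respects the clusters. Off the walls it is $D_U$, which is block diagonal. On a wall it is
$\chi_UD_U+\chi_{U'}\Gamma D_{U'}$, so $H$ and $dH$ belong to $\mathcal T$. By \eqref{overlap}
we have $|\det H|\geq e^{-CK}$. The Cayley--Hamilton theorem then shows that $H^{-1}$, and hence
$\beta$, belong to $\mathcal T$.

Fix one sector $U$ at $P$. By (2), the determinant of each cluster block of $W_U^{-1}W$ has
winding number $k=O(K)$ around the annulus. Multiply one column of $W$ in that cluster by
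$((z-P)/|z-P|)^{-k}$. Doing this for all clusters and all $P$ makes the winding numbers zero,
and preserves the properties obtained so far.

{\em Extension towards $P$.} Let $\pi$ be a smooth map from $0<|u|\leq\rho$ to the annulus. We
take it to preserve $\arg u$, to be the identity near $|u|=\rho$, and to be radial projection
onto $|u|=\rho/2$ inside that circle. Let $\eta(|u|)$ be a cutoff function, equal to $0$ for
$|u|\geq\rho/2$ and to $1$ for $|u|\leq\rho/4$. Replace $H$ by
$$
H(\pi(u))\exp\big(-\eta(|u|)\,C'K\,\Re G(\pi(u))\big).
$$
This defines $W=W_UH$ consistently on the punctured disc. For $|u|\geq\epsilon$, the matrices
$H^{\pm1}$ and $\beta$ are still block diagonal off the walls and in $\mathcal T$ on the walls,
and $\beta_{ii}=O(K)$.

For $|u|\leq\rho/4$ the new $H$ is independent of $|u|$, and $\beta_{ji}$ has been multiplied by
$\exp(-C'K\Re g_{ij}(\pi(u)))$. For $C'$ large, this makes the blocks with $\Re g_{ij}>0$
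bounded. Those with $\Re g_{ij}<0$ remain exponentially small. So $\beta=O(K)$ on
$\epsilon\leq|u|\leq\rho/4$. By Lemma \ref{filling}, applied to each cluster, we can extend $W$
over $|u|\leq\epsilon$ with $\beta=O(K)$ and $H^{\pm1}=e^{O(K)}$, still respecting the clusters.

{\em The weights.} Choose one index $i_0$ in each cluster. For $i$ in that cluster put
$$
\psi_i=\Re g_{i_0}+\eta_1(|u|/\epsilon)\,\Re g_{ii_0},
$$
where $\eta_1$ is a cutoff function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Since
$g_{ii_0}=O(u^2)$, this differs from $\Re g_i$ by $O(\epsilon)$ in $C^1$ norm.

It remains to check (1) and (3) for $|u|\leq\rho$. For $|u|\geq\epsilon$ the matrix
$e^{tG}H^{-1}e^{-tG}$ is $e^{O(K)}$, by the definition of $\mathcal T$ and the choice of $\rho$.
For $|u|\leq\epsilon$ the exponentials are at most $e^{C\epsilon t}$, and they equal $1$ at the
center. This gives (1).

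For (3), only pairs within a cluster matter. On $|u|\leq\epsilon$ we have $\psi_{ij}=0$, so (b)
holds. Further out, $\beta_{ji}$ vanishes off the walls. On a wall where $\Re g_{ij}<0$ we have
(a) for any $\delta_1\leq\delta$. On a wall where $\Re g_{ij}>0$ we have (b) for
$|u|\leq\rho/4$. For $|u|\geq\rho/4$ on such a wall, $\psi_{ij}$ is bounded below by a positive
constant independent of $\epsilon$, while $\beta=e^{O(K)}$. So (a) holds there for small enough
$\delta_1$.
\end{proof}

\section{Proofs}
\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Put $S_M=\Sigma_\ast\cap\Sc$. Its size is given by \eqref{count}. Consider a path of length
$<M+1$ which avoids $\Sigma_\ast$ until it ends at $\sigma\in\Sigma_\ast$. We will show that the
corresponding branch of $f$ satisfies \eqref{growth}, and that it is holomorphic at $\sigma$ if
$\sigma\notin\Sc$. The theorem then follows from Corollary \ref{continuation}. Indeed, a path as
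in the theorem can be given a small detour at each passage through $\Sigma_\ast-S_M$, and by
induction these detours do not affect the continuation.

Winding around $\sigma$ costs arbitrarily little length. So it suffices to treat a sector of
opening $\pi/2$ about a generic direction. Rotating $A$, $t$ and $\zeta$, we may assume that
this is the positive real direction, and that the points of $\Sigma_\ast$ have distinct real
parts. Choose $\delta_2<1/4$ so that the disc $|\zeta-\sigma|\leq3\delta_2$ contains no other
point of $\Sigma_\ast$, and so that our branch is reached at $\zeta_1=\sigma+\delta_2$ by a path
of length $\leq M+1$. Choose $\delta_0>0$ less than one tenth of $\delta_1$, of $\delta_2$, and
of the gaps between the real parts of the points of $\Sigma_\ast$.

{\em Placing the cycles.} The compact set
$$
\Omega=\{\,|\zeta-\sigma|\leq2\delta_2,\quad
\Re(\zeta-\sigma-\delta_0)\geq-\tfrac12|\zeta-\sigma-\delta_0|\,\}
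$$
avoids $\Sigma_\ast$ and is star-shaped about $\zeta_1$. The flow used in Corollary
\ref{continuation} leaves a small disc about $\zeta_1$ free of the image of $g^0(\Hh)$. Follow
it by the dilation about $\zeta_1$ which expands a small homothetic copy of $\Omega$ to
$\Omega$. Cut off its vector field outside a small neighborhood of the moving copy. This adds at
most $4\delta_2<1$ to $\int\sup|F_\tau|\,d\tau$. Proposition \ref{lifting} now gives a control
with $\ell\leq\ell_\ast$ and $g(\Hh)\cap\Omega=\emptyset$, for which \eqref{series} represents
our branch on $\Omega$. For this control,
\begin{equation}
\label{position}
\Re(g-\sigma)\leq
\begin{cases}
\delta_0&\mbox{if }|g-\sigma|\leq2\delta_2,\\
-3\delta_0&\mbox{if }\delta_2\leq|g-\sigma|\leq2\delta_2 .
\end{cases}
\end{equation}

The compact set $\{|g-\sigma|\leq2\delta_2\}\subset\Hh$ is a finite disjoint union of compact
pieces, on the $j$-th of which $|\arg(\zeta_1-g)-2\pi j|<\pi/2$. Choose a smooth
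$\chi_j:\Hh\to[0,1]$ which vanishes off the $j$-th piece, and equals $1$ on its part where
$|g-\sigma|\leq\delta_2$. The portion of \eqref{series} weighted by $1-\sum\chi_j$ is
holomorphic for $|\zeta-\sigma|<\delta_2$. The portion weighted by $\chi_j$ is, up to an entire
function, the Laplace transform along the ray $\arg t=-2\pi j$ of $m_{\chi_j}(W_0)$ times
bounded factors. Changing the determination of $t$ only changes $B$, and does not affect
$\delta_1$. So we may treat one $\chi=\chi_j$, with $t>0$. We claim that
\begin{equation}
\label{claim}
\|m_\chi(W_0)\|\leq e^{t\Re\sigma+O(K)},
\end{equation}
and that $m_\chi(W_0)=O(e^{t(\Re\sigma-\delta_0/2)})$ if $\sigma\notin\Sc$.

{\em Changing the gauge.} Choose $\epsilon$ with $C_1\epsilon(1+\sup L)\leq\delta_0$, and let $W$
and $\psi_i$ be given by Proposition \ref{goodgauge}. In all cases
$|\beta_{ji}|\leq O(K)e^{t\psi_{ij}}$. Apply Lemma \ref{invariance} to the pair $W_0$, $W$. The
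connection form of $W_0$ has blocks $O(t^{1-\nu/n})e^{t\Re g_{ij}}$. By (1), the matrix
$H=W^{-1}W_0$ satisfies
$$
|H_{ji}|\leq e^{O(K)+C_1\epsilon t}\,e^{t(\Re g_i-\psi_j)} .
$$
In each term, including the factors at $p$ and $q$, the exponents add up to $t$ times an
integral along the history. The integrand is $d\Re g_i$ before the factor $H$, and $d\psi_i$
after it. This integral is at most $\Re g+C_1\epsilon L$. Where $d\chi\neq0$, the second case of
\eqref{position} applies. Summing with the help of Lemma \ref{mass}, we get
$$
\|m_\chi(W_0)-m_\chi(W)\|\leq e^{t(\Re\sigma-2\delta_0)+o(t)} .
$$

{\em The estimate in the new gauge.} Consider a point of $\Delta_k$ where $\chi\neq0$, and put
$$
\psi_I=\psi_{i_k}(q)-\psi_{i_0}(p)+\sum_{a=1}^k\psi_{i_{a-1}i_a}(z_a).
$$
As above, $\psi_I\leq\Re g+\delta_0\leq\Re\sigma+2\delta_0$. If alternative (3a) holds for one of
the factors, the integrand of $m_\chi(W)$ is at most
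$$
e^{O(K)}(CK)^ke^{t(\psi_I-\delta_1)}\leq e^{O(K)}(CK)^ke^{t(\Re\sigma-\delta_0)} .
$$

Otherwise (3b) holds at every $z_a$ with $i_{a-1}\neq i_a$. Replace each of these points by the
center $P_a$ of its disc, and let $\sigma'$ be the resulting value of $g_I$. The integrand is
then at most $e^{O(K)}(CK)^ke^{t\Re\sigma'}$, and $\Re\sigma'\leq\psi_I$. Since
$\ell\leq\ell_\ast$, we have $\sigma'\in\Sigma_\ast$. Since
$\lambda_{i_{a-1}}(P_a)=\lambda_{i_a}(P_a)$, the sheets join up to a continuous path in $V$, so
$\sigma'\in\Sc$. By the choice of $\delta_0$, either $\sigma'=\sigma$ or
$\Re\sigma'\leq\Re\sigma-\delta_0$. The simplex has volume $1/k!$, and
$\sum_k(CK)^k/k!=e^{O(K)}$. Both claims follow.

If $\sigma\notin\Sc$, the Laplace transform of $m_\chi(W_0)$ is therefore holomorphic at
$\sigma$. In general, \eqref{claim} bounds it for $|\arg(\zeta-\sigma)|\leq\pi/4$ by
$$
\int_T^\infty\exp\big(-\delta t/2+Ct^{1-c/N}\log t\big)\,dt,\qquad\delta=|\zeta-\sigma| .
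$$
The exponent is at most $-\delta t/4$ once $t^{c/N}\geq C'\delta^{-1}\log(1/\delta)$, for a large
constant $C'$. Estimating the integrand up to that point gives \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hullcor}]
Take $T=0$. By P\'olya's theorem \cite{Levin}, $\hull(m)$ is the smallest compact convex set
outside of which $f$ is holomorphic. Its extreme points are thus singular. Its boundary points
can be reached from outside by paths of bounded length, so the extreme points belong to one
finite set $S_M$. For the estimate, write $m(t)=\frac1{2\pi\ii}\oint f(\zeta)e^{\zeta t}d\zeta$.
Integrate over the curve at distance $|t|^{-c}\log|t|$ from the polygon, and use
\eqref{growth}.
\end{proof}

\section{Optimality of the exponent}
\label{optimality}

We now prove Theorem \ref{sharp}. Thus $N=1$, $c<1$ and $\kappa=t^{1-c}$. The idea is that
singularities of smaller order would force the solutions to follow the exponentials $e^{tg_i}$ at
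all scales near a point where the threshold is attained. A suitable lower order term makes this
impossible at one particular scale.

\subsection*{The family}
We use the following construction of opers \cite[\S2]{opers}. There is a holomorphic family of
bundles $E_\hbar$ of rank $n$ such that any differentials $\omega_j\in H^0(X,K_X^j)$,
$1\leq j\leq n$, define an $\hbar$-connection given in the uniformizing coordinate by
$$
\hbar\,d+\Big(X_-+\sum_j\omega_j(x)X_{j-1}\Big)dx .
$$
The matrices are constant. The nonzero entries of $X_-$ are exactly those on the subdiagonal,
$X_j$ is supported on the $j$-th superdiagonal, and $X_0=1$. The $\omega_j$ can be chosen to give
any characteristic polynomial. As there is a cyclic vector, this is also the minimal polynomial.

Choose them to give $V$. Let $P$ lie under a point where the local threshold equals $c$; we may
include $P$ in $\Rr$. Add to $\omega_n$ the product of $\hbar$, a large constant $\Lambda$, and a
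differential which does not vanish at $P$. In the frame generated by the cyclic vector, $A$ is
multiplication by $\xi$ modulo $\Phi$, and $B=\Lambda B_1+B_0$. Here $B_0$ and $B_1$ do not depend
on $t$ or $\Lambda$, and
\begin{equation}
\label{determinant}
\det(\xi-A-hB_1)=\Phi(x,\xi)-h\,\omega(x),\qquad\omega(P)\neq0 .
\end{equation}
Normalize $G(P)=0$. For $q$ near $P$, let $m(q)$ be the transport from $P$ to $q$, and let
$f(q,\zeta)$ be its Laplace transform with $T=0$. Write $|q|$ for $|u(q)|$. We will show that for
some $q$, the transform of $m(q)$ or of $m(q)^{-1}$ has a singularity of order at least $1/c-1$.

\subsection*{Projectors at $P$}
For the path from $P$ to $q$, each element of $\Sigma_\ast$ is the sum of some $g_i(q)$ and an
element of a finite set independent of $q$. So there is $\delta>0$ such that, for $q$ near $P$,
the only obstacles in $|\zeta|\leq2\delta$ to continuation along paths of a fixed bounded length
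are the $g_i(q)$. Moreover $f$ is holomorphic for $|\zeta|>C|q|$. It satisfies
$\partial_xf=(B-A\partial_\zeta)f$, so by the Cauchy--Kovalevskaya theorem its continuations are
jointly holomorphic in $(q,\zeta)$.

Cover a punctured neighborhood of $P$ by narrow sectors $U$, overlapping in walls as in
\S\ref{choice}. For each $U$ choose $|\vartheta|<\pi/4$ and $0<\eta<\pi/8$ such that all the
$g_{ij}(q)$, for $i\neq j$ and $q$ in a slightly larger sector, make an angle at least $2\eta$
with the line $\rr e^{\ii\vartheta}$. For now let $t$ be complex, with
$|\arg t+\vartheta|\leq\pi/2-\eta$. Call a quantity {\em negligible} if it is
$O(e^{-\delta'|t|})$, where $\delta'>0$ does not depend on $\Lambda$, nor on $q$ close to $P$.

Deform the contour of the inverse Laplace transform into loops around the disjoint slits from
$g_i(q)$ to $g_i(q)-\delta e^{\ii\vartheta}$, joined by pieces within $O(|q|)$ of
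$-\delta e^{\ii\vartheta}$. Writing $m_i(q)$ for the integral over the $i$-th loop, we get
$m(q)=\sum_im_i(q)$ up to a negligible term. Integration by parts shows that each $m_i$ satisfies
\eqref{ode} up to negligible boundary terms. Since $m(q)^{\pm1}=O(e^{C|q||t|})$, there are
matrices $\pi_i(t)$, independent of $q$, such that $m_i(q)-m(q)\pi_i$ is negligible. The reversed
path gives matrices $\pi_i'$ in the same way. Locally uniformly in $q$,
\begin{equation}
\label{soft}
\|m(q)\pi_i\|\leq e^{\Re(tg_i(q))+o(|t|)},\qquad
\|\pi_j'm(q)^{-1}\|\leq e^{-\Re(tg_j(q))+o(|t|)} .
\end{equation}

Hence $\|\pi_j'\pi_i\|\leq e^{\Re(tg_{ij}(q))+o(|t|)}$ for every $q$. Letting $q\to P$ shows that
this product has subexponential growth. For $i\neq j$, one fixed $q$ shows that it decays
exponentially on an edge of the sector of $t$. By the Phragm\'en--Lindel\"of principle it is
negligible for $t>0$.

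From now on $t>0$. Modulo negligible terms we have $\sum\pi_i=\sum\pi_i'=1$. It follows that
$\pi_i=\pi_i'$ and that these are orthogonal idempotents, again modulo negligible terms. We write
$\pi_i^U$ when the sector matters. On a wall $U\cap U'$, \eqref{soft} shows that
\begin{equation}
\label{wall}
\pi_j^U\pi_i^{U'}\ \mbox{is negligible if }\Re g_{ij}<0\mbox{ on the wall}.
\end{equation}
Fix $\rho$, independent of $\Lambda$, so small that the factors $m^{\pm1}$ and $e^{\pm tg_i}$ on
$|u|\leq\rho$ leave all these errors negligible.

Let $W$ be the solution \eqref{regular} on a small open subset of $U\cap\{|u|<\rho\}$. Write $W_i$
for its $i$-th block of columns, and $W_i^\ast$ for the $i$-th block of rows of $W^{-1}$. For
$j\neq i$, the constant matrices $W_i^\ast m\pi_j$ and $\pi_jm^{-1}W_i$ have exponentially small
product. To see this, estimate them by \eqref{soft} at two different points. Since
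$W_i^\ast W_i=1$, it follows that $W_i^\ast m\pi_im^{-1}W_i\to1$. A matrix which is idempotent
modulo negligible terms is either negligible or of norm at least $1/2$. Therefore, for large $t$,
\begin{equation}
\label{nonzero}
\|\pi_i\|\geq1/2 .
\end{equation}

\subsection*{The critical scale}
Take $(j,a,b)$ realizing the minimum in Lemma \ref{threshold}, scaled so that the denominator is
$1$. Then $a+b=c$. Put $h=\Lambda/t$. Choose a disc $\dd$ in the $x$-plane, of radius
$\asymp h^a$, on which $|x|\asymp h^a$. We take it to lift into one sector $U\cap\{|u|<\rho\}$,
and to be so thin in angle that Lemma \ref{basis} applies. Let $i\in\Jj$ correspond to the root
$j$. On $\dd$ we have $|\varrho|\asymp h^b$, and
$$
\prod_{l=1}^n\max(|\varrho|,|\lambda_l-\lambda_i|)\asymp h .
$$
Let $Q$ be the direct sum of the bases of Lemma \ref{basis} for the various clusters. Then
$F=e^{-tg_i}Q^{-1}m\pi_i$ satisfies
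$$
\partial_xF=\big(t\mathsf M+O(|\varrho|/h+1/|x|)\big)F,\qquad
\mathsf M=Q^{-1}(A+hB_1-\lambda_i)Q .
$$
Here $\mathsf M=\diag(\lambda_l-\lambda_i)+O(\varrho)$, and $|\det\mathsf M|\asymp h$ by
\eqref{determinant}. Dividing the $l$-th row by $\max(|\varrho|,|\lambda_l-\lambda_i|)$ gives a
bounded matrix with determinant $\asymp1$. So $\mathsf M^{-1}=O(1/|\varrho|)$.

These constants do not depend on $\Lambda$. We have $|\varrho|/h=t|\varrho|/\Lambda$ and
$t|\varrho x|=\Lambda^c\kappa$. Thus we can fix $\Lambda$ so large that, for large $t$,
$\|F\|\leq C|x|\kappa^{-1}\|\partial_xF\|$ on $\dd$. By Cauchy's inequality, the supremum of
$\|F\|$ on a concentric disc is halved each time its radius is decreased by $C'h^a/\kappa$. We
conclude that for some $\epsilon_1>0$,
\begin{equation}
\label{decay}
\|F\|\leq e^{-\epsilon_1\kappa}\sup_\dd\|F\|\quad\mbox{at the center of }\dd .
\end{equation}

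\subsection*{The maximum principle}
On each sector consider the subharmonic function
$$
\Psi_U=\log^+\max_i\max\big(\|e^{-tg_i}m\pi_i^U\|,\ \|e^{tg_i}\pi_i^Um^{-1}\|\big).
$$
At any point of $U$ with $|u|\leq\rho$, multiplying the two matrices gives
$\|\pi_i^U\|\leq2e^{2\Psi_U}$.

Near a point of the circle $|u|=\rho$, expand $m\pi_i$ in the solution \eqref{regular}. By
\eqref{soft}, and since $\Re g_{ij}$ has no local minimum, the blocks $j\neq i$ make an
exponentially small contribution to $e^{-tg_i}m\pi_i$. The remaining contribution is
$Q(1+\Xi)D^{-1}$ times a constant matrix. The same reasoning applies to $\pi_im^{-1}$. Hence, on
the arc of this circle in $U$,
$$
|\Psi_U(q)-\Psi_U(q')|\leq C\kappa|q-q'|+O(\log t).
$$
Choose finitely many points on each arc, so closely spaced that the first term is at most
$\epsilon_1\kappa/4$ between neighbors.

Suppose that for all these points $q$, the singularities at $\pm g_i(q)$ used above have order
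less than $1/c-1$. Take $k<1/c-1$ greater than all these orders, and put $k'=k/(k+1)<1-c$. Shrink
the loops defining the $m_i$, and their analogues for $m^{-1}$, to radius $t^{-1/(k+1)}$. This
gives $\Psi_U=O(t^{k'})$ at our points. Consequently:
\begin{itemize}
\item $\Psi_U\leq\epsilon_1\kappa/4+O(t^{k'})$ on $|u|=\rho$;
\item $\log\|\pi_i^U\|\leq O(t^{k'})$, and hence $\Psi_U=O(t^{k'})$ on $|u|=1/t$;
\item $|\Psi_U-\Psi_{U'}|=O(t^{k'})$ on each wall.
\end{itemize}
For the last assertion, insert $1\equiv\sum_j\pi_j^U$ next to $\pi_i^{U'}$. The terms carrying an
exponential factor greater than $1$ are negligible by \eqref{wall}.

Let $\chi_U(\arg u)$ be a partition of unity subordinate to the sectors. For large constants $C'$
and $C''$, the function
$$
\max_{U\ni u}\big(\Psi_U+C't^{k'}\chi_U\big)+C''t^{k'}(\log|u|)^2
$$
is subharmonic on $1/t<|u|<\rho$. Indeed, near an edge of $U$ the maximum is attained by the
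neighboring sector, and the last term compensates for the Laplacian of $\chi_U$. By the maximum
principle,
$$
\Psi_U\leq\epsilon_1\kappa/4+O(t^{k'}\log^2t)\leq\epsilon_1\kappa/3
$$
throughout the annulus, and in particular over $\dd$.

The matrices $Q^{\pm1}$ are bounded by a power of $t$. At the center of $\dd$, \eqref{decay} now
gives
$$
\|\pi_i\|\leq\|e^{tg_i}\pi_im^{-1}\|\,\|e^{-tg_i}m\pi_i\|+o(1)
\leq t^Ce^{-\epsilon_1\kappa/3}+o(1).
$$
This contradicts \eqref{nonzero}. So one of the singularities has order at least $1/c-1$, and by
Theorem \ref{main} its order is exactly $1/c-1$. This proves Theorem \ref{sharp}. \qed

\section{Conclusion}
\label{conclusion}

The extremal families of \S\ref{optimality} are opers, but essential singularities already occur
for pencils. On the trivial bundle take $\theta=\omega J$, where $\omega$ is a holomorphic one-form
and $J$ is a nilpotent Jordan block of size $n$. Let $\nabla=d+\omega J'$, where $J'$ is the
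elementary matrix in the opposite corner. The eigenvalues of $tJ+J'$ are the $n$-th roots of
$t^{n-1}$. If $\int_\gamma\omega\neq0$, then $f$ has a singularity of order $n-1=1/c-1$ at the
origin.

Some questions remain. Theorem \ref{sharp} determines the largest order for each spectral curve
when $N=1$, but not the order for each Higgs bundle. That can be smaller, as it is in the diagonal
case of \cite{abmade}. When $c<N$ we have not decided whether the logarithmic factor in
\eqref{growth} is needed. Finally, we have bounded the singularities without computing their
expansions, and we do not determine which points of $\Sc$ actually occur.

\end{document}
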